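\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\II}{\mathcal I}
\newcommand{\BB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\Ent}{\mathsf H}
\newcommand{\vr}{\mathbf r}
\newcommand{\ve}{\varepsilon}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Dirichlet's theorem on manifolds]{Dirichlet's theorem on manifolds and Hausdorff dimension}
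\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $\xi\in\R^n$, viewed as a vector or as a linear form, let $\overline\delta(\xi)$ be the infimum of those $\ve$ by which both bounds in Dirichlet's theorem can be multiplied at all large scales. We prove that there is $\ve_0(n)<1$ with the following property. For every $\ve>\ve_0$ and every connected analytic submanifold $M\subset\R^n$ not contained in an affine hyperplane, the set $\{\overline\delta<\ve\}$ has exactly the same Hausdorff codimension in $M$ as in $\R^n$. The same is true of the points which are badly approximable with a given small constant.

This gives a common refinement of theorems of Shah and of Beresnevich on two problems going back to Davenport and Schmidt. The main tool is a rigidity theorem for a single diagonal element acting on the space of lattices: positive entropy along lines forces the lines to fill a set of full dimension.
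\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $d=n+1$. For $\xi\in\R^n$ and $t>0$ define $\delta_t(\xi)$ by one of the formulas
\begin{equation}\label{delta}
\begin{gathered}
\min_{(p,q)\in(\Z^n\times\Z)\smallsetminus0}\max\big(e^{t/d}\|q\xi+p\|_\infty,\ e^{-nt/d}|q|\big),\\
\min_{(p,q)\in(\Z\times\Z^n)\smallsetminus0}\max\big(e^{nt/d}|q\cdot\xi+p|,\ e^{-t/d}\|q\|_\infty\big).
\end{gathered}
\end{equation}
The first treats $\xi$ as a vector and the second as a linear form. Our theorems hold for either choice. Dirichlet's theorem says that $\delta_t(\xi)\le1$. It {\sl can be $\ve$-improved} for $\xi$, written $\xi\in\DI_\ve$, if $\delta_t(\xi)<\ve$ for all large $t$. Let $\overline\delta(\xi)$ and $\underline\delta(\xi)$ be the upper and lower limits of $\delta_t(\xi)$ as $t\to\infty$, and put
$$
D_\ve=\{\overline\delta<\ve\}=\bigcup_{\ve'<\ve}\DI_{\ve'},\qquad B_c=\{\underline\delta>c\}.
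$$
Thus $D_1$ is the set of Dirichlet improvable points and $B_0$ is the set of badly approximable ones. Davenport and Schmidt \cite{DS2} showed that $B_0\subset D_1$ and that $D_1$ is Lebesgue null.

They also began the study of these sets on submanifolds, proving in \cite{DS1} that almost no point of the parabola lies in $\DI_\ve$ when $\ve<4^{-1/3}$. Call a connected real analytic submanifold of $\R^n$ {\sl nonplanar} if no affine hyperplane contains it. Kleinbock and Weiss \cite{KW} extended the result of \cite{DS1}, for small $\ve$, to a class of measures which includes volume on nonplanar manifolds. The restriction on $\ve$ was removed by Shah.

\begin{thm}[\cite{Sh}]\label{shah}
If $M$ is nonplanar and $\ve<1$, then $M\cap\DI_\ve$ has measure zero in $M$.
\end{thm}

In the opposite direction, Davenport's problem on badly approximable points of manifolds was solved by Badziahin and Velani \cite{BV} for planar curves and by Beresnevich in general. Here and below $\dim$ is Hausdorff dimension.

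\begin{thm}[\cite{Be}]\label{beres}
If $M$ is nonplanar, then $\dim(M\cap B_0)=\dim M$.
\end{thm}

So $M\cap D_\ve$ is null, while its dimension tends to $\dim M$ as $\ve\to1$. What is this dimension? In $\R^n$ itself one knows that $\dim\DI_\ve<n$ for $\ve<1$ \cite{KMi}, and the behavior of $\dim\DI_\ve$ and $\dim B_c$ as $\ve,c\to0$ is described in \cite{CC,YZ,Si}. On manifolds, Theorem \ref{beres} has been strengthened to winning properties \cite{BNY,DaS}, and estimates for $M\cap B_c$ appear in \cite{KoW}; see also \cite{Kh} for curves of matrices. As far as we know, no exact formula with a fixed constant was available, even for the parabola.

We show that $M$ meets these sets as if it were in general position. For an open interval $\II\subset\R$ let
$$
S(\II)=\{\xi\in\R^n:\ \underline\delta(\xi)\in\II,\ \overline\delta(\xi)\in\II\}.
$$

\begin{thm}\label{main}
For every $n\ge2$ there are $0<c_0<\ve_0<1$ such that for any nonplanar $M\subset\R^n$ and any open interval $\II\supset[c_0,\ve_0]$,
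$$
\dim\big(M\cap S(\II)\big)=\dim S(\II)-\codim M.
$$
In particular, for all $\ve>\ve_0$ and all $c<c_0$,
\begin{align*}
\dim(M\cap D_\ve)&=\dim D_\ve-\codim M,\\
\dim(M\cap B_c)&=\dim B_c-\codim M.
\end{align*}
\end{thm}

Combined with what is known in $\R^n$, this implies Theorems \ref{shah} and \ref{beres}; see \S\ref{examples}. The constants $c_0,\ve_0$ do not depend on $M$. We do not compute them, and we make no claim of equality outside the stated range.

The upper bound holds for any condition of the same dynamical type. Let $X=\SL_d(\R)/\SL_d(\Z)$, and let $a_t$ and $u(\xi)$ be as in \eqref{groups} below. For $Y\subset X$ denote by $Y^\eta$ its $\eta$-neighborhood, and put
$$
E(Y)=\{\xi:\ a_tu(\xi)\Z^d\in Y\text{ for all large }t\}.
$$

\begin{thm}\label{upper}
There is $\kappa=\kappa(n)>0$ such that for any nonplanar $M$, any closed $Y\subset X$ and any $\eta>0$,
$$
\dim\big(M\cap E(Y)\big)\le\max\big(\dim E(Y^\eta)-\codim M,\ \dim M-\kappa\big).
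$$
\end{thm}

For almost every translate of $M$, such a bound is a consequence of Marstrand's slicing theorem. The difficulty is to treat the given $M$. In this respect Theorem \ref{upper} is an analogue of Furstenberg's slicing conjecture, proved by Shmerkin \cite{Shm} and Wu \cite{Wu}. The lower bound is closer in spirit to the stable intersections of Moreira and Yoccoz \cite{MY}, although we may not perturb either set.

Both bounds are proved for curves first. An expanded piece of a curve is almost a line, and a set of positive dimension on the curve gives rise to a stationary random sequence of lines. In \S\ref{rigid} we prove that these lines fill a set of full dimension, unless they are abnormally close to algebraic subspaces. This is what allows arguments valid for almost every line to be applied to a given curve. In \S\ref{recur} we construct a height function which controls the cusp and the algebraic subspaces together. The upper bound is proved in \S\ref{secupper} and the lower bound in \S\ref{seclower}.

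The use of tangent measures in \S\ref{rigid} is inspired by \cite{HS}. The product structure found there is a relative of that in \cite{BPS}, and we exploit it as in the Darmois--Skitovich theorem. Growth of transverse dimension under unipotent flows is also the theme of \cite{LMWY}, and \cite{So} treats leafwise dimension close to one. The height function is built on \cite{EMM}, with a summation over the centralizer as in \cite{SY}. Ratner's theorems are not used.

\section{Positive entropy along lines}\label{rigid}

\subsection{The correspondence}
Let $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$, so that $X=G/\Gamma$ is the space of unimodular lattices. A {\sl frame} of $x\in X$ is any $g\in G$ with $x=g\Gamma$. Fix a Riemannian metric on $G$ which is right invariant and left $\SO(d)$-invariant. Put
\begin{equation}\label{groups}
a_t=\begin{pmatrix}e^{t/d}I_n&0\\0&e^{-nt/d}\end{pmatrix},\qquad u(\xi)=\begin{pmatrix}I_n&\xi\\0&1\end{pmatrix},
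\end{equation}
and let $v(\xi)=u(\xi)^T$ and $u_s=u(se_1)$. Let $Z$ be the centralizer of $\{a_t\}$, let $P=Z\,v(\R^n)$, and let $P_\delta$ be the $\delta$-ball in $P$. Conjugation by $a_t$ multiplies the arguments of $u$ and $v$ by $e^t$ and $e^{-t}$ respectively. An element close to the identity can be written uniquely as $p\,u(\xi)$ with $p\in P$. If $p\in P_\delta$, the forward orbits of $x$ and $px$ stay $O(\delta)$-close.

Let $\Delta(x)$ be the least supremum norm of a nonzero vector of $x$, or of the dual lattice, according to the choice made in \eqref{delta}. Then $\delta_t(\xi)=\Delta(a_tu(\xi)\Gamma)$. The function $\log\Delta$ is Lipschitz, and the sets $\{\Delta\ge c\}$, $c>0$, are compact. We call $a_tu(\xi)\Gamma$ the {\sl orbit of} $\xi$. From now on norms are Euclidean.

Let $\ell_0=\spa(e_1,e_d)$. A frame $g$ determines a point and a line through it in projective space:
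$$
q(g)=g^{-1}\R e_d,\qquad \ell(g)=g^{-1}\ell_0 .
$$
The points $q(u_sg)$ run along $\ell(g)$. The space $\Gr$ of lines has dimension $2n-2$.

Fix an integer $b\ge2$ and put $a=a_{\log b}$. Let $\mu$ be an ergodic $a$-invariant probability measure on $X$, and let $h=h_\mu(a)/\log b$. We need two standard facts.

\smallskip\noindent
(E1) There is a measurable partition with bounded atoms subordinate to the $u(\R^n)$-orbits. Let $\mu_y$ be the conditional measure on the atom of $y$, transferred to $\R^n$ by $\xi\mapsto u(\xi)y$. Its germ at $0$, up to scalars, is $a$-equivariant, and $\mu_y(B(0,\rho))=\rho^{h+o(1)}$ as $\rho\to0$ for a.e.\ $y$. The same holds for $v(\R^n)$, with measures $\mu_y^-$. See \cite[\S\S6--7]{EL}.

\smallskip\noindent
(E2) There are compact sets $\Sigma\subset G$, with $\mu(\Sigma\Gamma)$ arbitrarily close to $1$, such that $q(\Sigma)$ has upper box dimension at most $h$.

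\smallskip
To see (E2), take a bounded $\Omega\subset G$ which injects into $X$ and has large measure. For a.e.\ $g\in\Omega$ let $N$ be the first return time, and let $a^Ng\gamma\in\Omega$ with $\gamma\in\Gamma$. As $N$ is integrable and $\|\gamma\|\ll b^N$, the partition by $(N,\gamma)$ has finite entropy. By the theorems of Abramov, Shannon--McMillan--Breiman and Egorov, on a set of large measure the itineraries up to time about $N$ take at most $b^{(h+o(1))N}$ values. If $a^Ng\gamma$ and $a^Ng'\gamma$ both lie in $\Omega$, then $a^Ng'g^{-1}a^{-N}$ is bounded, so $q(g)$ and $q(g')$ are $O(b^{-N})$-close.

\subsection{Walks}
A {\sl walk} is a stationary random sequence $(x_k,j_k)_{k\in\Z}$ in $X\times\{0,\dots,b-1\}$ such that
$$
x_{k+1}=u_{j_k}a\,x_k .
$$
Put $\sigma_k=\sum_{i\ge0}j_{k+i}b^{-i-1}$ and $y_k=u_{\sigma_k}x_k$. Then $y_{k+1}=ay_k$, so the law $\mu$ of $y_0$ is $a$-invariant. Let $\mathcal F$ be generated by $x_0,j_{-1},j_{-2},\dots$. The {\sl entropy} of the walk is $\alpha=\Ent(j_0\,|\,\mathcal F)/\log b$, where $\Ent$ is Shannon entropy.

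Suppose that the walk is ergodic. The chain rule and the ergodic theorem show that the conditional probability of the digits $j_0,\dots,j_{N-1}$ given $\mathcal F$ is $b^{-(\alpha+o(1))N}$ almost surely. So for $\alpha'<\alpha$ there are events $\mathcal E$, of probability arbitrarily close to $1$, such that for all intervals $I$
\begin{equation}\label{frost}
\mathrm{Prob}\big(\mathcal E\cap\{\sigma_0\in I\}\,\big|\,\mathcal F\big)\ll|I|^{\alpha'} .
\end{equation}
Together with (E2), this gives $h\ge\alpha$.

Let $\End(x)$ be the ring of real matrices mapping the lattice $x$ into itself. Say that $x$ is {\sl diophantine} if there is $C$ such that
\begin{equation}\label{dioph}
\big\|(A-\zeta)|_{\ell_0}\big\|\ge(2+\|A\|)^{-C}
\end{equation}
for every nonscalar $A\in\End(x)$ and every eigenvalue $\zeta\in\mathbb C$ of $A$.

\begin{thm}\label{rigidity}
Consider an ergodic walk of positive entropy for which $x_0$ is almost surely diophantine. If $\BB\subset\Gr$ has upper box dimension less than $2n-2$, then almost surely no frame $g$ of $x_0$ has $\ell(g)\in\BB$.
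\end{thm}

We fix such a walk for the rest of this section.

\subsection{Conditional measures are nonplanar}
Write $A^+$ and $A^-$ for the last column and the last row of a matrix $A$, with the corner entry removed.

\begin{lem}\label{noB}
There is $C$ such that for all large $H$ the set of $y$ admitting a nonscalar $A\in\End(y)$ with $\|A\|\le e^H$ and $\|A^+\|\le e^{-CH}$ has $\mu$-measure less than $1/10$. The same is true with $A^-$ in place of $A^+$.
\end{lem}

\begin{proof}
Outside an event of small probability, $x_0$ lies in a compact set, \eqref{dioph} holds with a fixed exponent $C_0$, and \eqref{frost} applies. Write $A=u_{\sigma_0}A_0u_{-\sigma_0}$. There are $O(e^{d^2H})$ possibilities for $A_0\in\End(x_0)$. Since $\det(A-A_{dd})\ll e^{(d-C)H}$, some eigenvalue $\zeta$ satisfies
$$
\|(A_0-\zeta)(e_d-\sigma_0e_1)\|\ll e^{(1-C/d)H}.
$$
By \eqref{dioph} this confines $\sigma_0$ to an interval of length $O(e^{(C_0+1-C/d)H})$. For large $C$ the first claim follows from \eqref{frost}.

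If $\|A^-\|\le e^{-(C+2)H}$, take $b^k\asymp e^{(C+2)H}$. Then $A'=a^{-k}Aa^k$ belongs to $\End(a^{-k}y)$, with $\|A'\|\ll e^H$ and $\|A'^+\|\ll e^{-(C+1)H}$. So the second claim follows from the first.
\end{proof}

\begin{prop}\label{nonplanar}
For a.e.\ $y$, the measures $\mu_y$ and $\mu_y^-$ vanish on all proper affine subspaces of $\R^n$.
\end{prop}

\begin{proof}
We use only ergodicity, $h>0$ and Lemma \ref{noB}. These are preserved by passing to dual lattices, so it is enough to treat $\mu_y$.

Let $k$ be the least dimension of an affine subspace charged by $\mu_y$ with positive probability, and suppose $k<n$. Distinct charged $k$-planes meet in null sets. Hence with positive probability exactly one of them passes through $0$, and it is determined by the germ of $\mu_y$. By ergodicity it exists a.e.\ and equals a fixed subspace $V$. Refine the partition by $u(V)$-orbits. Now $\mu_y$ is carried by $V$, vanishes on its proper affine subspaces, and still has local dimension $h$.

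Put $W=V\oplus\R e_d$, and let $\pi$ be the orthogonal projection onto $W^\perp\ne0$. Choose $\Sigma$ as in (E2), of measure greater than $0.999$, so that on $\Sigma\Gamma$ the atoms are uniformly bounded and the estimate in (E1) is uniform.

\smallskip
{\sl Step 1: there are few subspaces $g^{-1}W$.} For a small $c>0$ let $\Sigma'$ be the set of $g\in\Sigma$ with the following property. With $\mu_{g\Gamma}^{\otimes(k+1)}$-probability at least $c$, the points $\xi_0,\dots,\xi_k$ span a simplex of volume at least $c$ and all $u(\xi_i)g\Gamma$ lie in $\Sigma\Gamma$. We may assume that $\mu(\Sigma'\Gamma)>0.995$.

The points $q(u(\xi_i)g)$ lie in finitely many $\Gamma$-translates of $q(\Sigma)$, which we cover by $\rho^{-h-o(1)}$ balls of radius $\rho$. For fixed $g$, each ball accounts for $\mu_{g\Gamma}$-mass at most $\rho^{h-o(1)}$. So at least $\rho^{-(k+1)h+o(1)}$ tuples of balls arise from $g$. Each such tuple determines $g^{-1}W$ up to $O(\rho)$. Consequently $\{g^{-1}W:g\in\Sigma'\}$ has upper box dimension zero.

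\smallskip
{\sl Step 2: an automorphism nearly preserving $W$.} Put $c'=h/3d^2$ and fix any $C$. We claim that for large $N$, for all $y$ outside a set of measure $0.02$, there is $A\in\End(y)$ whose first $n$ rows are $O(1)$ and which satisfies
\begin{equation}\label{auto}
b^{c'N}\le\|A\|\ll b^N,\qquad\|\pi A|_W\|\le b^{-CN}.
\end{equation}
Choose frames in $\Sigma'$ measurably, and divide the subspaces of Step 1 into $b^{o(N)}$ cells of diameter $b^{-(C+2)N}$. Let $y\in\Sigma\Gamma$, and let $a^Ny$ have frame $g_1\in\Sigma'$. Consider the $\xi\in V$ such that $u(\xi)y\in\Sigma\Gamma$ and $a^Nu(\xi)y$ has a frame $g_2\in\Sigma'$ with $g_2^{-1}W$ in the cell of $g_1^{-1}W$. Outside a set of $y$ of measure $b^{-hN/2+o(N)}$, these $\xi$ have $\mu_y$-mass at least $b^{-hN/2}$.

For each of them, $A=a^{-N}g_1g_2^{-1}a^Nu(\xi)$ preserves $y$. It has all the required properties except possibly the lower bound on $\|A\|$. The matrix $A$ determines $\xi$ up to $O(b^{-N})$. So the matrices of norm less than $b^{c'N}$ account for mass at most $b^{(d^2c'-h+o(1))N}$, which is less than $b^{-hN/2}$. The claim follows.

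\smallskip
{\sl Step 3: an algebra.} Fix a large constant $\Lambda$ and let $H_0\to\infty$. Put $R=\Lambda^{100d^2+2}H_0$, and let $\cA_H(y)$ be the $\Q$-span of
$$
S_H(y)=\big\{A\in\End(y):\ \|A\|\le e^H,\ \|\pi A|_W\|\le e^{H-R}\big\}.
$$
Its dimension increases with $H$ and is at most $d^2$. So for some $H=\Lambda^iH_0$ with $0\le i<100d^2$, we have $\cA_H(y)=\cA_{\Lambda H}(y)$ with probability at least $0.99$. Call $y\in\Sigma'\Gamma$ {\sl stable} if this equality holds, and write $\cA(y)$ for the common space.

Since $S_HS_H\subset S_{2H+1}$, the space $\cA(y)$ is an algebra with identity. It is a proper subalgebra of $\End(y)\otimes\Q$. Indeed, $\End(y)$ is a unimodular lattice, whereas $d^2$ elements of $S_H(y)$ span a volume $O(e^{d^2H-R})$.

Take $N$ with $\Lambda H/3\le N\log b\le\Lambda H/2$. With probability greater than $0.9$, the points $y$ and $a^{\pm N}y$ are stable and Step 2 provides $A\in S_{\Lambda H}(y)$. Fix such a $y$. Conjugation by $a^{\pm N}$ maps $S_H$ into $S_{\Lambda H}$, so $\cA(a^{\pm N}y)=a^{\pm N}\cA(y)a^{\mp N}$.

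The radical $\mathcal J$ of $\cA(y)$ is the kernel of the trace form. If $\mathcal J\ne0$, then $E=\mathcal J\R^d$ is a proper nonzero subspace, rational with respect to $y$. By Cramer's rule its covolume is at most $e^{C_1H}$, with $C_1=C_1(d)$. The same bound holds for $a^{\pm N}E$ with respect to $a^{\pm N}y$. But one of $a^N,a^{-N}$ multiplies the covolume of $E$ by at least $b^{N/d}/2$. This is a contradiction for large $\Lambda$.

So $\cA(y)$ is semisimple and proper, and its commutant is not reduced to scalars. By Cramer's rule the commutant contains a nonscalar $B\in\End(y)$ with $\|B\|\le e^{C_1H}$. Comparing the first $n$ rows of $BA=AB$ gives
$$
\|B^+\|\ll\|B\|/\|A\|\le e^{(C_1-c'\Lambda/3)H}.
$$
For large $\Lambda$ this contradicts Lemma \ref{noB}.
\end{proof}

\subsection{Tangent measures}
Choose a frame $g$ of $y_0$ measurably. Let $\nu$ be a convex combination, with positive coefficients, of all $\Gamma$-translates of the law of $\ell(g)$. For $\ell\in\supp\nu$, pull $\nu$ back to $T_\ell\Gr$ by the exponential map and dilate by $b^r$. We regard the result $\nu_{\ell,r}$ as a point of the space of Radon measures with $0$ in their support, taken modulo scalars, with the vague topology.

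Covering $\Gr$ by balls of radius $\ve\rho/2$ shows that, for $\ve<1$,
\begin{equation}\label{doubling}
\nu\big\{\ell:\ \nu(B(\ell,\ve\rho))\le c\,\nu(B(\ell,\rho))\big\}\ll c\,\ve^{-(2n-2)} .
\end{equation}
Hence the laws of $(\ell,\nu_{\ell,r})$, where $\ell$ has law $\nu$, are tight. Choose $R_i\to\infty$ along which their averages over $0\le r<R_i$ converge, and disintegrate the limit as $\int\PP_\ell\,d\nu(\ell)$. The first marginal is fixed, so test functions need only be measurable in $\ell$.

The measures $\PP_\ell$ do not change if other smooth local coordinates are used. By the Besicovitch differentiation theorem, they also do not change if $\nu$ is replaced by a restriction or by an equivalent measure. In particular they are $\Gamma$-equivariant.

A frame $g$ gives coordinates on $T_{\ell(g)}\Gr$ through the chart
$$
(\theta,p)\mapsto g^{-1}\spa(e_1+\theta,\ e_d+p),\qquad\theta,p\in\spa(e_2,\dots,e_n).
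$$
The frames $ag$, $u_sg$ and $v(w)g$ have the same line as $g$. In these frames, the vector with $g$-coordinates $(\theta,p)$ has coordinates
\begin{equation}\label{coords}
(\theta,bp),\qquad(\theta,p-s\theta),\qquad(\theta-w_1p,p)
\end{equation}
respectively.

\begin{lem}\label{product}
For $\mu$-a.e.\ $g\Gamma$, $\PP_{\ell(g)}$-a.e.\ measure $\tau$ is, in $g$-coordinates, the product of a measure in $\theta$ and a measure in $p$.
\end{lem}

\begin{proof}
Place a cube of side $b^L$ uniformly at random so that it contains $0$, and divide it into cubes of side $b^{-L}$. Choose a small cube according to $\tau$. Let $I_L(\tau)$ be the mutual information between its $\theta$-index and its $p$-index, averaged over the placement. This is a bounded continuous function of $\tau$. If it vanishes for all $L$, then $\tau$ is a product.

Let $F(g\Gamma)=\int I_L\,d\PP_{\ell(g)}$, computed in $g$-coordinates. We claim that
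\begin{equation}\label{sumF}
\sum_{k\ge0}F(a^ky)\ll L^2\log b\qquad\text{for a.e.\ }y.
\end{equation}
Integrating against the invariant measure $\mu$ then gives $F=0$, as required.

Fix a chart $(\theta,p)$ on $\Gr$. Let $\ell$ be distributed according to the normalized restriction of $\nu$ to a bounded Borel subset of the chart. Translate the $b$-adic grid at random. Let $U_i$ and $V_i$ be the cells of side $b^{-i}$ containing $\theta$ and $p$, and let $c(i,i')\ge0$ be the averaged conditional mutual information of $U_{i+1}$ and $V_{i'+1}$ given $U_i,V_{i'}$.

These numbers are mixed differences of $\Ent(U_i,V_{i'})$, so their sums over rectangles telescope. In particular, their sum over $0\le i<R$ and all $i'\ge0$ is at most $(n-1)R\log b$. Also, for $r\ge L$, the mean of $I_L$ for the measure dilated by $b^r$ in $\theta$ and by $b^{r+k}$ in $p$ is the sum of $c(i,i')$ over
$$
r-L\le i<r+L,\qquad r+k-L\le i'<r+k+L .
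$$
Sum over $k$ in a finite range, average over $r<R_i$, and pass to the limit. Since the Borel subset was arbitrary, we get \eqref{sumF} for $\nu$-a.e.\ $\ell$, with the coordinates of the chart in place of $g$-coordinates. Apply this to a countable dense set of linear changes of the chart. By continuity, for a.e.\ $\ell$ the bound holds in all linear coordinates on $T_\ell\Gr$.
\end{proof}

\begin{lem}\label{spans}
For $\mu$-a.e.\ $g\Gamma$ and $\PP_{\ell(g)}$-a.e.\ $\tau$, the support of $\tau$ contains $n-1$ linearly independent points with $g$-coordinates of the form $(0,p)$.
\end{lem}

\begin{proof}
Choose $y$ according to $\mu$, and then $\xi_1,\dots,\xi_{n-1}$ independently according to $\mu_y$. By Proposition \ref{nonplanar}, their projections $p_i$ to $\spa(e_2,\dots,e_n)$ are a.s.\ linearly independent. Let $g$ be the chosen frame of $a^{-r}y$. Each lattice $u(b^{-r}\xi_i)g\Gamma$ has law $\mu$, and the line of $u(b^{-r}\xi_i)g$ is the point $(0,-b^{-r}p_i)$ of the chart of $g$.

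Outside an event of small probability, all these frames lie in a compact subset of $G$, and $(-p_i)$ lies in a compact set $\mathcal C$ of bases. The laws of the lines are then bounded by a multiple of $\nu$. Apply \eqref{doubling} at these lines. For each $m$ we get $c_m>0$ such that, for large $r$, the closed balls of radius $1/m$ around the points $(0,-p_i)$ have $\nu_{\ell(g),r}$-mass at least $c_m$ times that of the unit ball. We can make the probabilities of failure summable in $m$, with small sum.

The existence of a basis in $\mathcal C$ satisfying finitely many of these inequalities is a closed condition on the measure, so it passes to the limit. The lemma follows by compactness of $\mathcal C$.
\end{proof}

\subsection{Proof of Theorem \ref{rigidity}}
By \eqref{frost}, the law of $\sigma_0$ given $x_0$ has no atoms. So, by Lemma \ref{product}, for typical $g$ and $\tau$ the measure $\tau$ is a product in $g$-coordinates and also in $u_sg$-coordinates for uncountably many $s$.

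Write $\tau=\tau_1\times\tau_2$ in $g$-coordinates. For such an $s$, \eqref{coords} shows that the translates of $\tau_2$ by $s\theta$, $\theta\in\supp\tau_1$, are proportional to one another. Note that $0\in\supp\tau_1$. The translations which multiply $\tau_2$ by a scalar form a closed group. We obtain:

\smallskip
$(*)$ {\sl if the $\theta$-coordinates of $\supp\tau$ span $\R^{n-1}$, then every translation by a vector $(0,p)$ multiplies $\tau$ by a scalar.}

\smallskip
By Proposition \ref{nonplanar} there is $w$ with $w_1\ne0$ such that $g'=v(w)g$ is typical as well. By Lemma \ref{spans} and \eqref{coords}, the hypothesis of $(*)$ holds in the frame $g'$. So $\tau$ is multiplied by a scalar under all translations with $g$-coordinates $(w_1p,p)$. In particular these vectors lie in $\supp\tau$, and $(*)$ applies in the frame $g$ too. The two families of translations generate $T_{\ell(g)}\Gr$. Therefore $\tau$ is Lebesgue measure times the exponential of a linear function.

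Suppose that $\nu(\overline\BB)>0$, and let $\nu'$ be the normalized restriction of $\nu$ to $\overline\BB$. By lower semicontinuity and Fatou's lemma,
$$
\liminf_{i\to\infty}\frac1{R_i}\sum_{r<R_i}\int\log_b\frac{\nu'(B(\ell,b^{-r}))}{\nu'(B(\ell,b^{-r-L}))}\,d\nu'(\ell)\ge(2n-2-o(1))L
$$
as $L\to\infty$. The sum telescopes. Moreover, $-\int\log\nu'(B(\ell,\rho))\,d\nu'$ is at most the logarithm of the number of $\rho/2$-balls needed to cover $\overline\BB$. So $\BB$ has upper box dimension $2n-2$, a contradiction. \qed

\section{Recurrence along curves}\label{recur}

\subsection{A contraction inequality}
Write $a=a'\beta^2$, where
\begin{align*}
a'&=\diag(b^{1/2},1,\dots,1,b^{-1/2}),\\
\beta&=\diag\big(b^{-\frac{n-1}{4d}},b^{\frac1{2d}},\dots,b^{\frac1{2d}},b^{-\frac{n-1}{4d}}\big).
\end{align*}
Note that $\beta$ commutes with $u_s$. Averages over $j$ are taken over $0\le j<b$.

\begin{lem}\label{linear}
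For nonzero decomposable $w\in\bigwedge^k\mathbb C^d$ with $1\le k\le n$,
$$
\avg_j\|u_ja'w\|^{-1/2}\ll b^{-1/4d}\max_\pm\|\beta^{\pm1}w\|^{-1/2},
$$
with an implied constant depending only on $n$.
\end{lem}

\begin{proof}
Write $w=w_0+w_1+w_2$, where $w_i$ has $i$ factors from $\ell_0$. The element $u_ja'=a'u_{j/b}$ fixes $w_0$ and $w_2$. For some $s_0\in\R$ it multiplies $\|w_1\|$ by at least a constant times $b^{1/2}\min(1,|j/b-s_0|+1/b)$. So the average is $O(N^{-1/2})$, where
$$
N=\max(\|w_0\|,\ b^{1/2}\|w_1\|,\ \|w_2\|).
$$
Expanding $w$ according to the principal angles between its subspace and $\ell_0$ gives $\|w_1\|^2\ge2\|w_0\|\|w_2\|$. Also $\beta w_i=b^{k/2d-i/4}w_i$. If $\|w_0\|\le\|w_1\|$, it follows that $\|\beta w\|\ll b^{-1/2d}N$. Otherwise $\|w_2\|\le\|w_1\|$, and then $\|\beta^{-1}w\|\ll b^{-1/2d}N$.
\end{proof}

\subsection{A height function}
Let $\K$ run over the fields $\Q[t]/(p)$, indexed by the monic irreducible integer polynomials $p$ of degree $m\le d$. Write $|\K|$ for the height of $p$. Let $\vr=(r_\iota)$ be a tuple of integers indexed by the embeddings $\iota:\K\to\mathbb C$. For a subspace $E\subset\K^d$ with Pl\"ucker vector $w$, whose coordinates generate the fractional ideal $\mathfrak a$, put
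$$
\hgt(E;\vr,g)=\Big(\mathrm N(\mathfrak a)^{-1}\prod_\iota\|\beta^{r_\iota}g\,\iota(w)\|\Big)^{1/m}.
$$
The subspaces $0$ and $\K^d$ have height $1$. Only finitely many subspaces have height below a given bound, and $\hgt(E;0,1)\ge1$. Moreover \cite{SV},
\begin{equation}\label{submod}
\hgt(E\cap E')\hgt(E+E')\le\hgt(E)\hgt(E').
\end{equation}
This inequality is proved place by place, so the twisting does not affect it. For a small $\omega>0$ let
$$
\psi_k(\vr,g\Gamma)=\max_{\dim E=k}\hgt(E;\vr,g)^{-1/2},\qquad f_\K=\sum_{k=0}^d\omega^{k(d-k)}\psi_k .
$$

\begin{lem}\label{emm}
If $\omega$ is small enough in terms of $n$ and $b$, then
$$
\avg_jf_\K(\vr,u_jax)\le Cb^{-1/4d}\sum_{\mathbf e\in\{1,2,3\}^m}f_\K(\vr+\mathbf e,x)+2,
$$
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
We follow \cite{EMM}. We have $f_\K(\vr,u_jax)=f_\K(\vr',u_ja'x)$, where $r'_\iota=r_\iota+2$. The elements $u_ja'$ change heights by a factor of at most $b^{C'}$, with $C'=C'(n)$. Let $0<k<d$, and let $E$ attain $\psi_k(\vr',x)$.

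Suppose that every other $k$-dimensional subspace has height greater than $b^{2C'}\hgt(E)$. Then $E$ attains $\psi_k$ at all the points $u_ja'x$, and we apply H\"older's inequality and Lemma \ref{linear} at each embedding.

Otherwise \eqref{submod} gives $\psi_k^2\le b^{C'}\psi_{k-i}\psi_{k+i}$ at $(\vr',x)$ for some $i\ge1$. By strict concavity of $k(d-k)$, the $k$-th term of $f_\K(\vr',u_ja'x)$ is then at most $b^{C'}\omega f_\K(\vr',x)$.
\end{proof}

Let $c=1/24d^2$ and $|\vr|=\max_\iota r_\iota$. With $B=B(n)$ to be specified in the next subsection, define
$$
\Phi_R(x)=\sum_\K|\K|^{-B}\sum_{\vr\in\{0,\dots,R\}^m}b^{-c|\vr|}f_\K(\vr,x),\qquad\Phi=\sup_R\Phi_R .
$$
Each $\Phi_R$ is continuous, proper and at least $2$. It changes by a factor of at most $2$ under elements $1+o(b^{-R/4})$ of $G$. Summing Lemma \ref{emm} gives
\begin{equation}\label{PhiR}
\avg_j\Phi_R(u_jax)\le Cb^{-1/8d}\,\Phi_{R+3}(x)+C_b ,
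\end{equation}
where $C$ does not depend on $b$.

\begin{lem}\label{finite}
If $\Phi(x)<\infty$, then $x$ is diophantine.
\end{lem}

\begin{proof}
Let $x=g\Gamma$, let $A$ and $\zeta$ be as in \eqref{dioph}, and put $\rho=\|(A-\zeta)|_{\ell_0}\|$. Take $\K=\Q(\zeta)$, so that $|\K|\ll\|A\|^d$. Let $E\subset\K^d$ be the kernel of a nonzero row of $g^{-1}Ag-\zeta$. Its Pl\"ucker vector $w$ is integral, and its conjugates are $O(\|A\|)$. At the given embedding,
$$
\|\beta^rgw\|\ll b^{-r/2d}(\|A\|+b^{r/4}\rho).
$$
Take $r_\iota=r$ at this embedding and $r_\iota=0$ at the others. Whenever $b^{r/4}\rho\le1$ we get
$$
\Phi(x)\gg\|A\|^{-Bd-1}\,b^{(1/4d^2-c)r}.
$$
As $c<1/4d^2$, this bounds $\rho$ from below by a power of $\|A\|$.
\end{proof}

\subsection{Curves}\label{curves}
Let $\varphi$ be a nonplanar analytic curve parametrized by arclength. Choose locally an analytic $z(s)\in\SO(n)\subset Z$ with $z(s)\varphi'(s)=e_1$.

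The polynomials of degree at most $2d^2$ in the entries of $z(s)u(\varphi(s))$ form a space of analytic functions whose dimension is bounded in terms of $n$. Apply \cite[Proposition 3.4]{KM1} near a point where the Wronskian of this space is nonzero. It shows that these functions are $(C,\vartheta_0)$-good, with $\vartheta_0=\vartheta_0(n)>0$. That is, on any subinterval $I$, the proportion of points where $|f|<\ve\sup_I|f|$ is at most $C\ve^{\vartheta_0}$.

Call a $b$-adic interval $J$ {\sl admissible} if this holds on the concentric interval $3^dJ$. Up to a countable set, the domain of $\varphi$ is a union of arbitrarily short admissible intervals. Fix one. Put $\vartheta=\vartheta_0/d$ and $B=2d/\vartheta$.

\begin{lem}\label{km}
For large $k$, uniformly in $\K$ and in $\vr$ with $0\le r_\iota\le k/d+4$,
$$
\int_Jf_\K\big(\vr,z(s)a^ku(\varphi(s))\Gamma\big)^{\vartheta}ds\ll1 .
$$
\end{lem}

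\begin{proof}
The $2m$-th power of the height of a fixed $E$ is one of the functions just considered, so the heights are $(C,\vartheta_0)$-good.

The matrices $\beta^{r_\iota}a^k$ contract no vector of $\R^n=\spa(e_1,\dots,e_n)$. For $1\le i\le n$ write $w\in\bigwedge^i\mathbb C^d$ as $w'+e_d\wedge w''$. The component of $u(\xi)w$ in $\bigwedge^i\mathbb C^n$ is $w'+\xi\wedge w''$. By nonplanarity, its supremum over $\xi\in\varphi(J)$ is $\gg\|w\|$. The supremum of a product of boundedly many good functions is comparable to the product of their suprema. So the supremum over $J$ of the height of $E$ is at least some $\rho\in(0,1]$, which depends only on the arc.

Apply \cite[Theorem 4.1]{KM1} to the poset of proper nonzero subspaces of $\K^d$. For $\ve\le\rho$, it gives the following outside a set of $s\in J$ of measure $O(\ve^{\vartheta_0})$. There is a flag $0=F_0\subset\dots\subset F_l=\K^d$ whose members have height at most $1$, such that every subspace comparable with all the $F_i$ has height at least $\ve$. For any $E$, \eqref{submod} yields
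$$
\hgt(E\cap F_{i+1})\ge\hgt(E\cap F_i)\,\hgt\big((E\cap F_{i+1})+F_i\big)\ge\ve\hgt(E\cap F_i).
$$
Thus $\hgt(E)\ge\ve^d$, and the lemma follows.
\end{proof}

Let $I\subset J$ be a $b$-adic interval of {\sl level} $k$, that is, of length $b^{-k}$. Let $s$ be its left endpoint and $I_0,\dots,I_{b-1}$ its children. Put
$$
x_I=z(s)a^ku(\varphi(s))\Gamma,\qquad\Phi(I)=\Phi_{\lfloor k/d\rfloor}(x_I).
$$
By Taylor's formula, for $0\le\sigma\le1$,
\begin{equation}\label{taylor}
\begin{gathered}
z(s)a^ku\big(\varphi(s+\sigma b^{-k})\big)\Gamma=u\big(\sigma e_1+O(b^{-k})\big)x_I,\\
x_{I_j}=\big(1+O(b^{-k})\big)u_ja\,x_I .
\end{gathered}
\end{equation}
Call $I$ {\sl exceptional} if $\Phi_{\lfloor k/d\rfloor+4}(x_I)>\Phi(I)+1$, or if $k$ is too small for the estimates above to apply.

\begin{prop}\label{margulis}
There is $c_1=c_1(n)>0$ such that for all large $b$ the following holds, with $\lambda=b^{-1/10d}$ and some $\Theta=\Theta(n,b)$.
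\begin{itemize}
\item[(a)] $\avg_j\Phi(u_jax)\le\lambda\max(\Phi(x),\Theta)$ for all $x\in X$.
\item[(b)] If $I$ is not exceptional, then $\avg_j\Phi(I_j)\le\lambda\max(\Phi(I),\Theta)$, and $\Phi(I_j)\asymp\Phi(I)$ for all $j$.
\item[(c)] The exceptional intervals of level $k$ have total length $O(b^{-c_1k})$. The mean of $\Phi(I)^\vartheta$ over the intervals of level $k$ is $O(1)$.
\item[(d)] If $x_I\to x$ along intervals whose levels tend to infinity, then $\Phi(x)\le\liminf\Phi(I)$.
\end{itemize}
\end{prop}

\begin{proof}
Parts (a) and (b) follow from \eqref{PhiR} and \eqref{taylor}. The lower bound for $\Phi(I_j)$ holds because $u_ja$ commutes with $\beta$. For (c), use Lemma \ref{km}, the subadditivity of $t^\vartheta$ and the convergence of $\sum|\K|^{-B\vartheta}$. Every term of $\Phi_{\lfloor k/d\rfloor+4}(x_I)-\Phi(I)$ has $|\vr|>k/d$, so one can take $c_1=c\vartheta/2d$. Part (d) follows from the continuity of each $\Phi_R$.
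\end{proof}

Call $I$ {\sl low} if $\Phi(I)\le\Theta$. By (b), a low interval which is not exceptional has at least $(1-\lambda)b$ low children.

\begin{lem}\label{ld}
Let $b$ be large. Suppose that $I$ is low and has no exceptional descendants at depths $0,\dots,L$. Among its descendants at depth $L$, the proportion having at least $L/10$ ancestors inside $I$ which are not low is $O(b^{-L/200d})$.
\end{lem}

\begin{proof}
Put $\Psi=\Phi+2\lambda\Theta$. Averaging over children multiplies $\Psi$ by at most $3/2$ at a low interval, and by at most $3\lambda$ at any other. Since $\Psi\ge2\lambda\Theta$, Markov's inequality bounds the proportion by $\lambda^{-1}(3/2)^L(2\lambda)^{L/10}$.
\end{proof}

\section{Theorem \ref{upper} and limit walks}\label{secupper}

\subsection{From measures to walks}
Let $\nu$ be a probability measure on an admissible interval $J$. For a $b$-adic interval $I$ of positive measure put $p_I(j)=\nu(I_j)/\nu(I)$. Suppose that each $I$ also carries a label from a compact metric space.

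A point $s\in J$ determines a sequence of nested intervals. It thus determines a sequence of digits $j_k$ and of {\sl states}, each consisting of a point $x_k\in X\cup\{\infty\}$, a probability vector $p_k$ and a label. A {\sl limit process} of $s$ is a stationary process whose law is a limit of empirical distributions of this sequence.

\begin{lem}\label{limit}
For $\nu$-a.e.\ $s$, every limit process has the following properties.
\begin{itemize}
\item[(a)] $x_{k+1}=u_{j_k}ax_k$, where $G$ fixes $\infty$.
\item[(b)] $p_0$ is the conditional law of $j_0$ given the states at times $k\le0$ and the digits at times $k<0$.
\item[(c)] If $\nu(I)\ll|I|^\alpha$ for all $I$, then $\E\,\Ent(p_0)\ge\alpha\log b$.
\end{itemize}
Almost every ergodic component satisfies {\rm(a)} and {\rm(b)}. If $x_0\in X$ on such a component, then it defines a walk of entropy at least $\E\,\Ent(p_0)/\log b$.
\end{lem}

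\begin{proof}
Part (a) follows from \eqref{taylor}. For (b), apply the strong law for martingale differences to $F_k\cdot(1_{j_k=j}-p_k(j))$, where $F_k$ runs over a countable dense family of continuous functions of finitely many past coordinates. For (c), apply it to $-\log p_k(j_k)-\Ent(p_k)$, which has bounded variance. Property (b) passes to ergodic components because invariant events are measurable with respect to the past. The last claim holds because conditioning on less information can only increase entropy.
\end{proof}

\subsection{The upper bound for curves}
Let $\kappa\le\min(c_1,1/10d)$. We prove Theorem \ref{upper} when $M$ is a curve. It suffices to consider an admissible $J$ so short that $z(s)$ is very close, in terms of $\eta$, to a constant $z_0$. Suppose that
$$
\dim\{s\in J:\varphi(s)\in E(Y)\}>\alpha>1-\kappa .
$$
We must show that $\dim E(Y^\eta)\ge\alpha+n-1$.

By Proposition \ref{margulis}(c), the points lying in infinitely many exceptional intervals form a set of dimension at most $1-c_1$. Remove them, and take a measure $\nu$ on the remaining set with $\nu(I)\ll|I|^\alpha$.

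Label $I$ by $\Phi(I)\in[2,\infty]$ and by the numbers $\log(\Phi(I_j)/\Phi(I))$, which are bounded when $I$ is not exceptional. Take a limit process of a typical point, and denote its labels by $m_k$ and $D_k(j)$. Then $m_{k+1}=m_ke^{D_k(j_k)}$. Also $\E D_0(j_0)\ge0$, because $\Phi\ge2$.

On the invariant event $\{m_0<\infty\}$, the variable $D_0(j_0)$ is a bounded coboundary, so its integral is zero. Hence its integral over $\{m_0=\infty\}$ is nonnegative. On the latter event $\sum_je^{D_0(j)}\le\lambda b$, and Jensen's inequality gives
$$
\Ent(p_0)+\sum_jp_0(j)D_0(j)\le\log(\lambda b)<\alpha\log b .
$$
By Lemma \ref{limit}, some ergodic component therefore has $m_0<\infty$ and defines a walk of entropy at least $\alpha$. It satisfies the hypotheses of Theorem \ref{rigidity}, by Proposition \ref{margulis}(d) and Lemma \ref{finite}. By construction, the whole $a_t$-orbit of $z_0^{-1}y_0$ lies in $Y^{\eta/2}$.

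Let $\mu$ be the law of $y_0$, take $\Sigma$ as in (E2), and let $\alpha'<\alpha$. By \eqref{frost}, there is a bounded set of frames $g$, representing $x_0$ with positive probability, with the following property. For all small $\rho$, the line $\ell(g)$ contains $\gg\rho^{-\alpha'}$ points which are $\rho$-separated and lie in a fixed finite union of $\Gamma$-translates of $q(\Sigma)$.

By Theorem \ref{rigidity}, along a sequence $\rho\to0$ we can select $\rho^{-(2n-2)+o(1)}$ of these lines which are $\rho$-separated. A ball of radius $\rho$ meets only $O(\rho^{-(n-1)})$ of them. Counting incidences gives $h\ge\alpha'+n-1$, and so $h\ge\alpha+n-1$.

Finally, take a $\mu$-typical $y$. The translates $a_tu(\R^n)\Gamma$ equidistribute, so one of them passes very close to $z_0^{-1}y$. Sliding along $P$ maps a neighborhood of $z_0^{-1}y$ in its $u(\R^n)$-orbit diffeomorphically into that translate, and moves forward orbits by less than $\eta/2$. Thus $E(Y^\eta)$ contains a diffeomorphic image of a set of positive $\mu_y$-measure. By (E1), $\dim E(Y^\eta)\ge h$. \qed

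\subsection{Manifolds}\label{manifolds}
Let $M$ be nonplanar of dimension $m\ge2$, and parametrize a neighborhood of any given point by a ball. Some polynomial curve in this ball passes through the given point, with nonzero derivative, and through $n+1$ points whose images are affinely independent. Its image in $M$ is nonplanar on every subarc.

Straighten this curve by a local analytic change of coordinates, and let $f$ be the resulting parametrization. The Wronskian of the derivative of $s\mapsto f(\xi+s\xi')$ is a nonzero analytic function of $(\xi,\xi')$. So almost every line segment in the domain of $f$ is mapped to a nonplanar curve.

Now use the slicing theorems \cite[Theorems 7.7 and 10.10]{Ma}. Let $F\subset\R^m$ be a Borel set and $\alpha>0$. If $\dim F>m-1+\alpha$, then a set of lines of positive measure meets $F$ in dimension at least $\alpha$. Conversely, if such a set of lines exists, then $\dim F\ge m-1+\alpha$. The first statement completes the proof of Theorem \ref{upper}. The second reduces the lower bound in Theorem \ref{main} to curves.

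\section{Theorem \ref{main} and the lower bound}\label{seclower}

We construct points of the curve whose orbits alternate between two regimes. In the first they copy orbits of points of $S(\II)$. In the second they only stay in a fixed compact set. Theorem \ref{rigidity} will show that the second regime takes a negligible proportion of the time. The first three lemmas allow us to pass from one regime to the other.

\subsection{Bounded orbit segments}
The following is a local form of the inclusion $B_0\subset D_1$.

\begin{lem}\label{gap}
Let $K,K'\subset X$ be compact, and suppose that $\Delta>e^{-T/d}$ on $K$. There are $0<c_0<\ve_0<1$ with the following property. If $a_\tau y\in K'$ for $t_1\le\tau\le t_2$, and if $a_{t_1-T}y$ and $a_{t_2+T}y$ lie in $K$, then $c_0<\Delta(a_\tau y)<\ve_0$ for $t_1\le\tau\le t_2$.
\end{lem}

\begin{proof}
Choose $T'$ with $\Delta>e^{-T'/d}$ on $K'$. Consider the set of $x\in K'$ such that, for each sign, either $a_{\pm T'}x\in K'$ or $a_{\pm t}x\in K$ for some $t\in[T,T+T']$. This set is compact and contains the points $a_\tau y$ in question.

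If $\Delta(x)=1$, then by Haj\'os' theorem \cite{Ha} the lattice $x$, or its dual, contains a coordinate vector. So for one of the signs $\Delta(a_{\pm t}x)\le e^{-t/d}$ for all $t\ge0$. Such an $x$ does not belong to our compact set.
\end{proof}

\subsection{Free times}
For a closed interval $\II_1$ write $E(\II_1)=E(\Delta^{-1}\II_1)$. Let $m(x)$ be the distance from $\log\Delta(x)$ to the logarithms of the positive endpoints of $\II_1$.

\begin{lem}\label{free}
There are a compact $K_1\subset X$ and $\sigma_0,c_2>0$, depending only on $n$, such that the following holds for any $\II_1$ and $T$. For all $\xi\in E(\II_1)$ outside a set of dimension at most $n-c_2$, with $y=u(\xi)\Gamma$, there is $t_0$ such that the times $t$ satisfying
\begin{equation}\label{freetime}
a_{t\pm T}\,y\in K_1,\qquad m(a_\tau y)\ge\sigma_0e^{-|\tau-t|}\ \text{ for all }\tau\ge t_0
\end{equation}
have lower density greater than $0.9$.
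\end{lem}

We call such times {\sl free}.

\begin{proof}
By \cite[Theorem 1.5]{KKLM} we can choose $K_1$ so that, outside a set of dimension at most $n-c(n)$ with $c(n)>0$, orbits spend an upper proportion less than $10^{-4}$ of their time outside $K_1$. We arrange this both in continuous time and along the sequence $y_j=a_{j\log2}\,y$.

Let $Z_\rho$ be the set of $x$ for which the maximum or the minimum of $\log\Delta(a_\tau x)$ over $0\le\tau\le\log2$ is within $\rho$ of the logarithm of an endpoint of $\II_1$. An interior extremal value of $\Delta^d$ equals $\max_{i\le n}|w_i|^n\,|w'_d|$ for two bounded primitive lattice vectors $w,w'$, possibly equal. The mean value formulas of Siegel and Rogers \cite{Ro} therefore show that $Z_\rho$ has Haar measure $O(\rho)$, uniformly in $\II_1$.

The $\rho$-neighborhood of $Z_\rho$ lies in $Z_{O(\rho)}$. Smooth its indicator function and apply effective equidistribution of expanding horospheres \cite[\S2]{KM2}. We get $c_3=c_3(n)>0$ such that, for $x$ in a bounded neighborhood of $K_1$ and any fixed $C$,
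\begin{equation}\label{skim}
\mathrm{Leb}\big\{\xi\in[0,1]^n:\ a_{l\log2}\,u(\xi)x\in Z_{C2^{-l}}\big\}\ll2^{-c_3l}.
\end{equation}

Fix a large $l_0$. Mark the interval $[j-l,j+l]$ whenever $l_0\le l\le j$ and $y_j\in Z_{2^{-l}}$. Suppose that the union of the marked intervals has upper density greater than $1/100$. Then for arbitrarily large $N$ there are disjoint marked intervals in $[0,N]$ of total length at least $N/400$.

Those whose first quarter contains no visit to $K_1$ have total length less than $N/800$. Shrink each of the others about its center, by at most one half, so that it begins with a visit to $K_1$. We obtain disjoint marked intervals $[j-l,j+l]$ with $y_{j-l}\in K_1$, $l\ge l_0/2$ and $\sum l\ge N/3200$.

Fix such a pattern of intervals. By \eqref{skim}, each interval leaves a proportion $O(2^{-c_3l})$ of the dyadic cubes of level $j+l$ inside a cube of level $j-l$. The number of patterns and the product of the implied constants are at most $2^{\ve N}$, where $\ve\to0$ as $l_0\to\infty$. So for large $l_0$ these $\xi$ form a set of dimension at most $n-c_3/4000$.

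For the remaining $\xi$, only finitely many intervals $[0,2j]$ are marked. Hence the second condition in \eqref{freetime} holds, with $\sigma_0=2^{-l_0-3}$, whenever $t/\log2$ is at distance more than $2$ from all marked intervals.
\end{proof}

\subsection{Steering in the central direction}

\begin{lem}\label{steer}
Given a compact $K\subset X$ and $\sigma>0$, there is a compact $K'\subset X$ with the following property. For every $\delta>0$ there is $t_*$ such that for any $y,y'\in K$ one can find $\xi,w\in\R^n$ of norm less than $\sigma$ and $t\le t_*$ with
$$
a_\tau u(\xi)y\in K'\quad(0\le\tau\le t),\qquad\mathrm{dist}\big(a_tu(\xi)y,\ v(w)y'\big)<\delta .
$$
\end{lem}

The point is that $K'$ does not depend on $\delta$.

\begin{proof}
Write $x\leadsto x'$ if there are forward orbit segments, inside a fixed compact set, which begin arbitrarily close to $x$ and end arbitrarily close to $x'$. This relation is preserved by $Z$. It is also transitive: perturb the first segment along $u(\R^n)$ so that its end differs from the beginning of the second by a small element of $P$. We use these properties a bounded number of times, with elements of a bounded subset of $Z$. So all our segments lie in one compact set.

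Let $o\in X$ be the lattice of a totally real field of degree $d$. Its orbit under the positive diagonal group is compact. The closure of $\{a_to\}$ is $Ao$ for a closed connected diagonal group $A$, and the flow on it is minimal. Thus $o\leadsto zo$ for all $z\in A$. We have $A\ne\{a_t\}$, since no algebraic number has exactly $n$ equal conjugates out of $n+1\ge3$. Hence the $Z$-conjugates of the Lie algebra of $A$ span that of $Z$, which is $\R\oplus\mathfrak{sl}_n$.

By equidistribution of expanding horospheres, for $y\in K\cup\{o\}$ and $z\in Z$ there are $\xi$, of norm less than $\sigma/2$, and $t$ such that $a_tu(\xi)y=v(w)z'o$. Here $w$ is small, and $z'\in Z$ approximates $z$ to any accuracy fixed in advance. The time $t$ is bounded uniformly in $y$. By minimality, $u(\xi)y\leadsto z'o$. For $y=o$ we also have $o\leadsto u(\xi)o$, and therefore $o\leadsto z'o$.

Choose $z_0,\dots,z_l\in Z$ with product $1$ such that the map
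$$
(s_1,\dots,s_l)\in A^l\ \mapsto\ z_0s_1z_1\cdots s_lz_l
$$
is a submersion at the identity. Replace the $z_i$ by sufficiently close approximations $z_i'$ with $o\leadsto z_i'o$. The image of a bounded subset of $A^l$ still covers a neighborhood $U$ of $1$ in $Z$. So $o\leadsto zo$ for all $z\in U$.

We have seen that $u(\xi)y\leadsto z'o$ with $z'$ close to $1$. Reversing time, $z''o\leadsto v(w)y'$ with $\|w\|<\sigma/2$ and $z''$ close to $1$. We may assume that $z'^{-1}z''\in U$, and then $u(\xi)y\leadsto v(w)y'$. Sliding along $P$ moves the beginning of a connecting segment into $u(\R^n)y$. For fixed $\delta$, the uniform bound on $t$ follows from the compactness of $K\times K$.
\end{proof}

\subsection{Choice of constants}
Put $\kappa=\min(c_1/4,\,c_2,\,1/400d)$. Fix $b$ so large that the results of \S\ref{recur} hold, $\lambda<1/100$ and $b^\kappa>2$. Fix $\sigma>0$ small compared with $\sigma_0$, in terms of $n$ only. We choose $\SO(n)$-invariant compact sets as follows.
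\begin{itemize}
\item $K_2$ contains the $1$-neighborhood of $K_1$. We take $T$ with $\Delta>e^{-T/d}$ on $K_2$.
\item $K_3$ contains $a_{-T}K_2$ and a neighborhood of $\{\Phi_0\le\Theta\}$ whose radius is large in terms of $n$, $b$ and $\sigma$. In particular, if $I$ is low of large level $k$, then the orbits of all points of $\varphi(I)$ lie in $K_3$ at times within $\log(b/\sigma)$ of $k\log b$.
\item $K_4$ contains the $1$-neighborhoods of $K_3$ and of the set $K'$ given by Lemma \ref{steer} for $K_3$ and $\sigma$.
\end{itemize}
Take $c_0,\ve_0$ from Lemma \ref{gap} with $K=K_2$ and $K'=K_4$. By Schmidt's theorem \cite{Sc} we have $\dim B_0=n$. So, applying Lemma \ref{gap} once more with a large set $K=K'$, we may decrease $c_0$ and increase $\ve_0$ to ensure that
\begin{equation}\label{large}
\dim S\big((c_0,\ve_0)\big)>n-\kappa .
\end{equation}
All these choices depend only on $n$.

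Let $\II\supset[c_0,\ve_0]$ be an open interval. The set $S(\II)$ is a countable union of sets $E(\II_1)$ with $\II_1\subset\II$ closed. So Theorem \ref{upper} and \eqref{large} give the upper bound in Theorem \ref{main}.

For the lower bound, fix
$$
1-\kappa<\alpha<\alpha'<\alpha''<\dim S(\II)-(n-1).
$$
Choose closed intervals $\II_1\subset\operatorname{int}\II_2$ and $\II_2\subset\II$ such that $[c_0,\ve_0]\subset\II_2$ and $\dim E(\II_1)>n-1+\alpha''$. Let $\delta>0$ be small in terms of these intervals. Let $J$ be an admissible interval on which $z(s)$ is within $\delta$ of a constant $z_0$. By \S\ref{manifolds}, it remains to prove that
\begin{equation}\label{goal}
\dim\{s\in J:\varphi(s)\in E(\II_2)\}\ge\alpha .
\end{equation}

Apply Lemma \ref{free}, Frostman's lemma and the theorems of Fubini and Egorov, and shift time. We obtain a set $F$ in a $u(\R^n)$-orbit, carrying a probability measure which gives mass $O(r^{n-1+\alpha''})$ to balls of radius $r$. We may take $F$ compact, with the following properties for all $y\in F$:
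\begin{itemize}
\item $\Delta(a_\tau y)\in\II_1$ for all $\tau\ge0$;
\item the time $0$ is free, in the sense of \eqref{freetime} with $t_0=0$;
\item free times fill at least $9/10$ of $[0,N]$ for all $N\ge N_0$, where $N_0$ does not depend on $y$.
\end{itemize}

Apply Lemma \ref{steer} with $y'\in z_0F$ in the support of this measure. Transport a small piece of the measure by sliding along $P$. For each $y\in K_3$ we get a probability measure $\rho_y$ on the $2\sigma$-ball in $\R^n$ with the following properties. It gives mass $O(r^{n-1+\alpha''})$ to balls of radius $r$, uniformly in $y$. For $\xi\in\supp\rho_y$, the orbit of $u(\xi)y$ stays $O(\delta)$-close to $K'$ up to a time $t\le t_*$, at which
\begin{equation}\label{entry}
a_tu(\xi)y=p\,v(w)\,z_0\,y'',\qquad p\in P_{O(\delta)},\quad\|w\|\le2\sigma,\quad y''\in F .
\end{equation}

\subsection{The construction}
Let $I$ be a low interval of level $k$. A low descendant $I'$ of level $k'$ is a {\sl successor} of $I$ if there are times with
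$$
k\log b\le t_1\le t_2-T,\qquad t_2\le k'\log b,
$$
such that the orbit of every point of $\varphi(I')$
\begin{itemize}
\item lies in $K_4$ during $[k\log b,t_1]$ and $[t_2,k'\log b]$,
\item lies in $\Delta^{-1}\II_2$ during $[t_1,t_2]$, and
\item lies in $K_2$ at the times $t_1+T$ and $t_2-T$.
\end{itemize}

By Proposition \ref{margulis}(c), at every large level half of $J$ is covered by intervals on which $\Phi$ is bounded by a constant. By part (b), a bounded number of levels later a quarter of $J$ is covered by low intervals. Let $k_0$ be such a level, and choose a low interval of level $k_0$ uniformly at random.

Having chosen a low interval $I$ of level $k$, apply the first of the following rules whose condition is met.
\begin{itemize}
\item[(i)] If $I$ has an exceptional descendant at some depth from $0$ to $\sqrt k$, stop, and choose a uniform point of $I$.
\item[(ii)] If $I$ has at least $b^{\alpha L}$ successors at some depth $1\le L\le\sqrt k$, take the least such $L$ and choose one of these successors uniformly.
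\item[(iii)] Choose a low child of $I$ uniformly. There are at least $b/2$ of them.
\end{itemize}
This defines a probability measure $\nu$ on $J$. An interval of level $k$ at which a rule is applied has measure $O(b^{-(1-\kappa)k})$. The number of intervals of level $k$ meeting the condition in (i) is $O(b^{(1-c_1/2)k})$. Since $\kappa\le c_1/4$, the probability of ever stopping is less than $1/2$ if $k_0$ is large.

Let $\BB\subset X$ be the set of limits of points $x_I$, where $I$ runs over intervals at which rule (iii) is applied and whose levels tend to infinity. It is a compact subset of $\{\Phi\le\Theta\}$.

\begin{prop}\label{thin}
For every $g_*\in G$, the set of lines $\ell(g)$ with $g\Gamma\in\BB$ and $\mathrm{dist}(g,g_*)<\delta$ has upper box dimension less than $2n-2$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$, let $L$ be large, and put $l=\lfloor\eta L\rfloor$. Identify $\xi\in\R^n$ with the point $q(u(\xi)g_*)$. For $g$ as in the statement and $0\le s\le1$ we have $u_sg\in P_{O(\delta)}u(\xi(s))g_*$. Here $\xi(s)$ parametrizes a segment of $\ell(g)$ and is $C^1$-close to $se_1$. Let $\mathcal N$ be the $b^{-L}$-neighborhood of our set of lines. We show that its measure is $O(b^{-l/2})$, which suffices.

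\smallskip
{\sl Step 1: most lines in $\mathcal N$ meet many copies of $F$.} Consider the $b$-adic cubes $Q$ of side $b^{-l}$ in $[1/8,7/8]\times[-1,1]^{n-1}$ such that $a_\tau u(\xi)g_*\Gamma\in K_3$ for all $\xi\in Q$ and $0\le\tau\le l\log b$. Let $\rho_0$ be Lebesgue measure on their union.

Let $g\Gamma\in\BB$. By Proposition \ref{margulis}(a), there are $\gg(1-\lambda)^lb^l$ intervals of level $l$ in $[1/4,3/4]$ along whose digits the sequence $x_{i+1}=u_{j_i}ax_i$, $x_0=g\Gamma$, keeps $\Phi\le\Theta$. By the choice of $K_3$, every line in $\mathcal N$ therefore meets the union of our cubes in length at least $2b^{-l/10}$.

In each cube $Q$, with center $\xi_Q$, replace Lebesgue measure by a rescaled copy of $\rho_y$ of the same mass $b^{-nl}$, where $y=a^lu(\xi_Q)g_*\Gamma$. Call the resulting measure $\rho$. Write
$$
I_s(f)=\iint\|\xi-\xi'\|^{-s}\,df(\xi)\,df(\xi').
$$
The ball estimate for $\rho_y$ gives $I_{n-1+\alpha'}(\rho)\ll1$. The signed measure $\rho-\rho_0$ has mass zero in each cube. So two cubes at distance $ib^{-l}$ contribute $O(b^{-(n+1)l}(1+i)^{-n-1})$ to its $(n-1)$-energy. Summing gives $I_{n-1}(\rho-\rho_0)\ll b^{-l}$.

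Let $\rho^\ell$ and $\rho_0^\ell$ be the slices of these measures on the line $\ell$, and let $|\cdot|$ denote total mass. Plancherel's theorem and \cite[Theorem 10.7]{Ma} give, respectively,
$$
\int\big(|\rho^\ell|-|\rho_0^\ell|\big)^2d\ell\ll I_{n-1}(\rho-\rho_0)\ll b^{-l},\qquad\int I_{\alpha'}(\rho^\ell)\,d\ell\ll1 .
$$
Thus all $\ell\in\mathcal N$ outside a set of measure $O(b^{-l/2})$ satisfy $|\rho^\ell|\ge b^{-l/10}$ and $I_{\alpha'}(\rho^\ell)\le b^{l/2}$. For such a line, $\ell\cap\supp\rho$ carries a probability measure giving mass $O(b^lr^{\alpha'})$ to balls of radius $r$.

\smallskip
{\sl Step 2: no line in $\mathcal N$ has this property.} Suppose that one does, and that it is $b^{-L}$-close to $\ell(g)$ with $g\Gamma\in\BB$. Choose an interval $I$ at which rule (iii) is applied, with $x_I$ extremely close to $g\Gamma$ and with level extremely large in terms of $L$. We measure time and depth from the level of $I$, and put $L_1=\lfloor L/2\rfloor$.

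Use \eqref{taylor} to transfer the measure from Step 1 to a probability measure $\nu'$ on $I$. It gives mass $O(b^{l-\alpha'L'})$ to each descendant at depth $L'$. Let $s\in\supp\nu'$. Up to time $L_1\log b$, the orbit of $\varphi(s)$, multiplied by $z_0$, stays $O(\delta)$-close to the orbit of $u(\xi)g_*\Gamma$ for some $\xi\in\supp\rho$. So it lies in $K_4$ until a time $t_1\le l\log b+t_*$, after which it follows the orbit of some $y''\in F$ as in \eqref{entry}.

By Lemma \ref{ld}, the points $s$ whose intervals fail to be low at $L_1/10$ or more of the first $L_1$ depths have $\nu'$-measure
$$
O\big(b^{\,l+(1-\alpha')L_1-L_1/200d}\big).
$$
This tends to $0$ for small $\eta$, because $1-\alpha'<1/400d$. Take any other $s\in\supp\nu'$. Comparing densities, we find $t_2$ such that $t_2-t_1$ is free for $y''$, the depth
$$
L'=\big\lceil\log_b(e^{t_2}/\sigma)\big\rceil
$$
lies in $[L_1/2,L_1]$, and the descendant $I'\ni s$ at depth $L'$ is low.

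For $t_1\le\tau\le t_2$, the orbit of every point of $\varphi(I')$ is within
$$
O\big(\delta+\sigma e^{t_1-\tau}+\sigma e^{\tau-t_2}\big)
$$
of $a_{\tau-t_1}y''$. The times $0$ and $t_2-t_1$ are both free for $y''$. By the choice of $\sigma$ and $\delta$, these orbits therefore lie in $\Delta^{-1}\II_2$ during $[t_1,t_2]$, and in $K_2$ at the times $t_1+T$ and $t_2-T$. They lie in $K_3$ during $[t_2,L'\log b]$ because $I'$ is low. So $I'$ is a successor of $I$.

Hence for some $L'\in[L_1/2,L_1]$ the successors at depth $L'$ have $\nu'$-measure $\gg1/L$. Their number is $\gg b^{\alpha'L'-\eta L}/L$, which exceeds $b^{\alpha L'}$ if $5\eta<\alpha'-\alpha$. But then rule (ii) would have been applied at $I$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We claim that for $\nu$-a.e.\ $s$ the levels at which rule (iii) is applied have density zero. Label an interval by $1$ if that rule is applied at it, and by $0$ otherwise. If the claim fails, Lemma \ref{limit} gives an ergodic process in which the label $1$ has positive probability.

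On that event $x_0\in\BB$, and $p_0$ is uniform on at least $b/2$ digits. So we have an ergodic walk of positive entropy. The event $\{\Phi(x_0)<\infty\}$ is forward invariant by Proposition \ref{margulis}(a), and hence has probability one. By Lemma \ref{finite}, $x_0$ is almost surely diophantine. Theorem \ref{rigidity} and Proposition \ref{thin} now show that $x_0\in\BB$ has probability zero. This contradiction proves the claim.

Let $s$ be a typical point at which the construction never stops. Steps of type (ii) starting at level $k$ have length at most $\sqrt k$. So by the claim, the interval of level $k$ containing $s$ has $\nu$-measure at most $b^{-(\alpha-o(1))k}$. By the mass distribution principle, these points form a set of dimension at least $\alpha$.

The orbit of such a $\varphi(s)$ lies in $\Delta^{-1}\II_2$ during the interval $[t_1,t_2]$ of each step of type (ii). In the gap between two consecutive such intervals it lies in $K_4$. It lies in $K_2$ at time $T$ before the gap begins and at time $T$ after the gap ends. By Lemma \ref{gap}, $\Delta$ takes values in $[c_0,\ve_0]\subset\II_2$ during the gap. Thus $\varphi(s)\in E(\II_2)$. This proves \eqref{goal}, and with it the theorem. \qed

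\section{Examples and applications}\label{examples}

\subsection{Dirichlet improvable points}
We have $D_\ve\subset\DI_\ve\subset D_{\ve'}$ for $\ve<\ve'$. So Theorem \ref{main} gives
$$
\dim(M\cap\DI_\ve)=\dim\DI_\ve-\codim M
$$
at every point $\ve>\ve_0$ where the monotone function $\dim\DI_\ve$ is continuous. This excludes at most countably many $\ve$.

Kleinbock and Mirzadeh \cite{KMi} proved that $\dim\DI_\ve<n$ for all $\ve<1$. By monotonicity in $\ve$, it follows that
$$
\dim(M\cap\DI_\ve)<\dim M\qquad\text{for every }\ve<1,
$$
with a gap that does not depend on $M$. This strengthens Theorem \ref{shah}.

For the parabola of Davenport and Schmidt, and more generally for the curve $(x,\dots,x^n)$, we get
$$
\dim\{x\in\R:(x,\dots,x^n)\in D_\ve\}=\dim D_\ve-(n-1)\qquad(\ve>\ve_0).
$$
With the second formula in \eqref{delta}, this is a statement about small values at $x$ of integer polynomials of degree at most $n$.

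\subsection{Badly approximable points}
Taking $\II=(0,2)$ recovers Theorem \ref{beres}. For vectors, $B_c$ is the set of $\xi$ with
$$
\liminf_{q\to\infty}\ q\min_{p\in\Z^n}\|q\xi+p\|_\infty^n>c^{\,n+1}.
$$
Any expansion of $\dim B_c$ as $c\to0$ now transfers to manifolds with no additional error term. For example, Simmons' asymptotic formula \cite{Si} gives, for every nonplanar $M$,
$$
\dim M-\dim(M\cap B_c)\sim\frac{n\,2^n}{(n+1)\,\zeta(n+1)}\,c^{\,n+1}\qquad(c\to0).
$$

\subsection{The range of the formula}
Some nonplanarity assumption is needed, since a rational hyperplane lies entirely in $D_\ve$ for every $\ve>0$.

We do not know whether the formula for $D_\ve$ holds for all $\ve>0$. Our restriction comes from two places. In \S\ref{secupper}, orbits which linger near the cusp or near algebraic subspaces are only shown to have codimension at least $\kappa$. In \S\ref{seclower}, orbit segments in a fixed compact set must be compatible with $\II$. In particular we do not determine the dimension of the set of singular points on the parabola, for which the formula would predict the value $1/3$.

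\end{document}
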